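# Polynomial automorphisms of ℂ² with real multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial automorphism of $\mathbb C^2$ of positive entropy. We prove that either $f$ is conjugate to a real automorphism of maximal entropy, or the arguments of the unstable multipliers of its saddle points are dense in the circle. In particular, real automorphisms of maximal entropy are characterized by the reality of their unstable multipliers. We also show that they are the only automorphisms having a slice of the forward Julia set contained in a smooth curve.

**MSC-2020 classification:** Primary 37F80, Secondary 32H50, 37C29

## 1. Introduction

Fatou [F] observed that the repelling multipliers of a rational function are real if its Julia set lies on a smooth curve. Eremenko and van Strien [ES] proved a converse: if these multipliers are real, then the Julia set lies on a circle, unless the function is a Lattès map.

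For polynomial automorphisms of $\mathbb C^2$, the natural examples with real multipliers are the real automorphisms of maximal entropy [BLS, BS2], such as real Hénon horseshoes. Cantat and Dujardin [CD1], extending work of Bedford and Kim [BK], studied the *unstably real* automorphisms, for which a holomorphic slice of the forward Julia set lies on a smooth curve. They showed that such a slice is a Cantor set and that all unstable multipliers are then real. To our knowledge, it has remained open whether real multipliers force a slice to lie on a curve, and whether either property forces the automorphism to be real. For the related problem of recovering a map from its multipliers, see [CD2].

We answer both questions, with no assumption on hyperbolicity or on the Jacobian.

The **first main result** is the two-dimensional counterpart of the Eremenko–van Strien theorem. If the arguments of the unstable multipliers are not dense in the circle, then the automorphism is conjugate to a real one of maximal entropy (Theorem 2.2). There is no exception of Lattès type.

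The **second main result**, which is used to prove the first, gives the same conclusion for all unstably real automorphisms (Theorem 2.3).

As in [ES], [JX] and [CD1, Section 6], we read information about multipliers from homoclinic orbits. If neither the stable nor the unstable slices lie on curves, we show that the homoclinic transition maps are affine in suitable formal coordinates. A potential-theoretic argument then makes these coordinates entire, which is impossible. The use of potential theory to decide convergence of formal series goes back to Hartogs; see [PM] for its role in small divisor problems.

Section 2 contains the preliminaries and the precise statements. Section 3 treats unstably real automorphisms. In Section 4 we exclude affine transition maps, and in Section 5 we prove the theorem on multipliers.

## 2. Real multipliers and real slices

### 2.1. Preparation

#### 2.1.1. Green functions and Julia sets

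The facts in this subsection are found in [FM, BS1, HO, BLS]. A polynomial automorphism $f$ of positive entropy is conjugate to a composition of maps $(z_1,z_2)\mapsto(P(z_1)-az_2,z_1)$ with $\deg P\ge2$. We assume that $f$ has this form. Let $d$ be its degree and $\delta$ its Jacobian, and put $\omega=dz_1\wedge dz_2$.

The Green functions $G^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic. They vanish exactly on the sets $K^\pm$ of points with bounded forward, respectively backward, orbit, and are pluriharmonic elsewhere.

For large $R$, the set $V=\{|z_1|\ge\max(|z_2|,R)\}$ is forward invariant, and $|z_1|$ increases along orbits in $V$. The function $G^+-\log|z_1|$ has a finite limit at infinity in $V$. The set $K^-\setminus V$ is bounded, and $z_2=o(z_1)$ at infinity in $K^-$.

Outside $K^+$, consider the closed holomorphic form $\theta=2\partial G^+$ and the vector field $Z$ defined by $\omega(Z,\cdot)=\theta$. The invariance of $G^+$ and the Cauchy estimates give
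$$f^*\theta=d\cdot\theta,\qquad Df\,Z=\tfrac{\delta}{d}\,Z\circ f,\qquad \|Z\|\asymp|z_1|^{-1}\ \text{ on }K^-\cap V. \tag{1}$$

Denote by $J^*$ the closure of the set of saddle periodic points. It is Zariski dense. An automorphism with real coefficients has *maximal entropy* if its entropy on $\mathbb R^2$ equals its entropy on $\mathbb C^2$. By [BLS], this is equivalent to $J^*\subset\mathbb R^2$.

If $G^+$ is not harmonic on a holomorphic disc $\Gamma$, the support of $dd^c(G^+|_\Gamma)$ is called a *slice*. Following [CD1], we call $f$ *unstably real* if some slice is contained in a $C^1$ curve.

#### 2.1.2. Homoclinic points

Whenever a saddle point $p$ is chosen, we pass to an iterate of $f$ that fixes it. Let $\lambda,\mu$ be the eigenvalues at $p$, with $|\mu|<1<|\lambda|$. Parameterize $W^u(p)$ and $W^s(p)$ by injective entire immersions $\psi,\chi$ such that
$$f\psi(x)=\psi(\lambda x),\qquad f\chi(y)=\chi(\mu y),\qquad\omega(\psi'(0),\chi'(0))=1 .$$
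Put
$$g=G^+\circ\psi,\quad E=\operatorname{supp}\Delta g,\quad \alpha=-\frac{\log|\mu|}{\log|\lambda|},\quad \varepsilon=\lambda^{-n},\quad\varepsilon'=\mu^n .$$
We have $g(\lambda x)=d\cdot g(x)$. Since $g$ is continuous, $E$ is non-polar near each of its points, in particular near $0$.

Let $H$ be the set of transverse intersections of $W^u(p)$ and $W^s(p)$ other than $p$. For $h\in H$, write
$$h=\psi(x_h)=\chi(y_h),\qquad c_h=\omega(\psi'(x_h),\chi'(y_h))\ne0 .$$
The set $H$ is dense in $J^*$, and the $x_h$ form a dense subset of $E$; see [BLS] and [DL, Lemma 5.1].

We use the following result [CD1, Proposition 2.2 and Theorem C].

**(CD)** *If $f$ is unstably real, then for every saddle point, $\lambda$ is real, $E$ is a nowhere dense subset of a line through $0$, and $g>0$ outside $E$.*

#### 2.1.3. Formal coordinates

Put $L(x,y)=(\lambda x,\mu y)$. The Poincaré–Dulac theorem provides a formal map
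$$\Psi=\sum\pi_{ij}x^iy^j=\sum\pi_j(x)y^j,\qquad \Psi(x,0)=\psi(x),\quad\Psi(0,y)=\chi(y),$$
such that $f\circ\Psi=\Psi\circ\widehat L$. Here $\widehat L=(\lambda x(1+\cdots),\mu y(1+\cdots))$, and the dots involve only monomials $x^iy^j$ with $i,j\ge1$ and $\lambda^i\mu^j=1$.

Each $\pi_j$ is entire. Indeed, by induction on $j$, the series $\mu^j\pi_j(\lambda x)-Df(\psi(x))\pi_j(x)$ is entire. Since $|\lambda|>1$, a formal solution of such a linear equation converges, and the equation extends it to $\mathbb C$. Likewise, the coefficient of each $x^i$ is entire in $y$.

Thus $\Psi$ defines a formal chart at every point of the two axes, and its Jacobian equals $1$ on them. For $h\in H$, the *transition map* $T_h$ is the formal map from $(x_h,0)$ to $(0,y_h)$ such that $\Psi\circ T_h=\Psi$.

Given $h,k\in H$ and large $n$, the $f^n$-image of a small disc of $W^u(p)$ around $h$ crosses a small disc of $W^s(p)$ around $k$, by the inclination lemma. Denote the crossing point by $[h,k]_n$, and its $f^{-n}$-image by $[h,k]^n$. These points of $H$ tend to $k$ and to $h$, respectively.

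*Asymptotic expansions of finite jets along such orbit segments can be computed formally, using $\widehat L^n$ and the transition maps.* To see this, retain in $\Psi$ the terms with $\min(i,j)<m$. This gives an entire map, in which $f$ agrees with a truncation of $\widehat L$ up to $O(|xy|^m)$ near compact parts of the axes. Along the segments in question, $|xy|=O(\vartheta^n)$ with $\vartheta<1$. Hence the error in the $r$-jet of the $n$-th iterate is $O(C_r^n\vartheta^{n(m-r)})$. The rates $C_r,\vartheta$ do not depend on $m$, because all but boundedly many steps occur arbitrarily close to the origin. Taking $m$ large makes the error smaller than any prescribed exponential.

Put $N=\pi_1$, so that $\omega(\psi',N)=1$. The map $\Pi(x,y)=\psi(x)+yN(x)$ is a holomorphic chart near any compact disc of the $x$-axis.

**Lemma 2.1.** *Let $h,k\in H$ and $n\to\infty$.*

1. *The maps $\zeta\mapsto\psi(\lambda^nx_h+\zeta/c_h)$ converge to $\psi$ locally uniformly. In the chart $\Pi$, they parameterize graphs $y=\mu^n(y_h+o(1))$.*
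2. *One has $c_{[h,k]_n}\to c_hc_k$.*
3. *There are saddle cycles passing arbitrarily close to $p$ whose unstable multipliers are $c_h\lambda^n(1+o(1))$.*

**Proof.** Near $(0,y_h)$, the curve $\psi(x_h+t/c_h)$ reads $(t+O(t^2),\,y_h+O(t))$. Applying $\widehat L^n$ with $t=\varepsilon\zeta$ gives (1), and (2) follows.

The map $T_h\circ\widehat L^n$ has a fixed point near $(0,y_h)$. Its differential there has trace $c_h\lambda^n(1+o(1))$ and determinant $\delta^n$, which gives (3); cf. [CD1, Section 6]. This orbit passes near $h$ only once. Its period is therefore exact also for the automorphism considered before passing to an iterate. ∎

### 2.2. Statements

Let $f$ be a polynomial automorphism of $\mathbb C^2$ of positive entropy.

**Theorem 2.2.** *Suppose that, for some open set $O$ meeting $J^*$, the arguments of the unstable multipliers of the saddle points in $O$ are not dense in the circle. Then $f$ is polynomially conjugate to a real automorphism of maximal entropy.*

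The proof is given in Section 5.

**Theorem 2.3.** *If $f$ is unstably real, then it is polynomially conjugate to a real automorphism of maximal entropy.*

The proof is given in Section 3.

**Corollary 2.4.** *The following are equivalent:*

- *(a) $f$ is polynomially conjugate to a real automorphism of maximal entropy;*
- *(b) all saddle points have real unstable multipliers;*
- *(c) a non-empty open subset of $J^*$ lies in a $C^1$ submanifold of real dimension two;*
- *(d) $f$ is unstably real.*

**Proof.** Clearly, (a) implies (b) and (c). By the two theorems, it remains to derive (d) from (c).

Choose a saddle point $p$ in the given part of $J^*$, and let $M$ be the submanifold. For $x\in E$, the points $\psi(\lambda^{-n}x)$ eventually lie in $M$. Taking $n$ with $(\lambda/|\lambda|)^n\to1$, we get $x\psi'(0)\in T_pM$. For the same reason, $T_pM$ contains a non-zero stable vector. Hence $T_pM$ meets $\mathbb C\psi'(0)$ in a real line, and $E$ lies in a line. ∎

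## 3. Unstably real automorphisms

In this section $f$ is unstably real. By (CD), we may assume that $E\subset\mathbb R$ and $\lambda>1$. For a scalar or vector function $F$, put $F^*(x)=\overline{F(\bar x)}$.

### 3.1. Symmetry of the Green function along an unstable manifold

**Lemma 3.1.** *One has $\lambda>d$ and $g(\bar x)=g(x)$.*

**Proof.** The function $g$ is positive and harmonic in the upper half-plane, with non-zero boundary values. By the Herglotz formula, $g(it)/t$ is strictly decreasing for $t>0$. Since $g(i\lambda)=d\cdot g(i)$, we obtain $d<\lambda$.

Thus $g$ grows sublinearly. The function $g(x)-g(\bar x)$ is harmonic on $\mathbb C$, because $E\subset\mathbb R$, and so it vanishes. ∎

On $\mathbb C\setminus E$, put $a=\theta(\psi')$, $b=\theta(N)$ and $m=b/a$. Lemma 3.1 gives $a^*=a$. Since $Df\,N(x)-\mu N(\lambda x)$ is an entire multiple of $\psi'(\lambda x)$, we have
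$$a(\lambda x)=\tfrac d\lambda\,a(x),\qquad m(\lambda x)=\tfrac\lambda\mu\,m(x)+\text{an entire function}. \tag{2}$$

**Lemma 3.2.** *There is an entire map $N_1:\mathbb C\to\mathbb C^2$ such that $\omega(\psi',N_1)$ is a non-zero constant $\nu$ and $\theta(N_1)^*=\theta(N_1)$.*

**Proof.** **(1)** Fix $h\in H$, and write the maps of Lemma 2.1(1) as $\Pi(\varphi_n,\eta_n\circ\varphi_n)$. Then $\varphi_n\to\mathrm{id}$ and $\eta_n=\mu^n(y_h+o(1))$. The functions $g(\lambda^nx_h+\zeta/c_h)$ are harmonic outside $c_h\mathbb R$ and converge to $g$. Hence $c_h$ is real, and these functions are invariant under $\zeta\mapsto\bar\zeta$. In other words,
$$g_n(\overline{J_n(x)})=g_n(x),\quad\text{where } g_n(x)=G^+\Pi(x,\eta_n(x)),\quad J_n=\varphi_n^*\circ\varphi_n^{-1}. \tag{3}$$
The maps $J_n$ are holomorphic and tend to the identity on every fixed disc.

Choose a closed round annulus $\Omega$ centred at $0$ that avoids $E$ and the zeros of $a$. Near $\Omega$, we have $2\partial g_n=(a+k_n')\,dx$, where
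$$k_n(x)=\int_0^{\eta_n(x)}\theta(\partial_y\Pi)\,dy=\mu^ny_h\,b(x)+o(\mu^n).$$
By (3), the function $\int_x^{J_n(x)}a+k_n^*(J_n(x))-k_n(x)$ is a constant $\kappa_n$. Therefore, uniformly on $\Omega$,
$$a(x)(J_n(x)-x)(1+o(1))=\kappa_n+\mu^ny_h\,b-\overline{\mu^ny_h}\,b^*+o(\mu^n).$$

Divide by $\max(|\kappa_n|,|\mu^ny_h|)$ and pass to a subsequence. The normalized functions $J_n(x)-x$ converge on $\Omega$, and hence on the disc that it surrounds. We obtain $(\kappa,\nu)\ne(0,0)$ such that
$$\kappa/a+\nu m-\bar\nu m^*$$
extends holomorphically to this disc. Here we use that the complement of $E$ in the disc is connected.

**(2)** Consider meromorphic functions on $\mathbb C\setminus E$ modulo those that extend holomorphically near $0$. By (2), the substitution $x\mapsto\lambda x$ multiplies the classes of $1/a$, $m$, $m^*$ by $\lambda/d$, $\lambda/\mu$, $\lambda/\bar\mu$, respectively. The first factor differs from the other two. The class of $1/a$ is non-zero, since $1<\lambda/d<\lambda$. Hence $\kappa=0$ and $\nu\neq0$.

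The function $e=\nu m-\bar\nu m^*$ is entire. For real $\mu$, this follows directly from (2). For non-real $\mu$, the class of $m$ is zero, and (2) makes $m$ itself entire. Since $e^*=-e$, the map $N_1=\nu N-\frac12e\,\psi'$ has the required properties. ∎

### 3.2. Proof of Theorem 2.3

Define an entire matrix function $A$ by $A\psi'^*=\psi'$ and $AN_1^*=N_1$. Along $\psi$, one has $\nu Z=\theta(N_1)\psi'-aN_1$. Consequently, $A(\nu Z)^*=\nu Z$.

Let $C$ be the middle circle of $\Omega$. We claim that $A$ is bounded on the circles $\lambda^nC$, uniformly in $n\ge0$.

Write $z_1(x)$ for the first coordinate of $\psi(x)$. On $\lambda^n\Omega$ with $n$ large, we have $\psi\in V$, $|z_1|\asymp e^{g}$ and $|a|\asymp(d/\lambda)^n$. So $g$ varies by $O(1)$ on the disc of radius $(\lambda/d)^n$ around a point of $\lambda^nC$. The Cauchy estimate gives $\|\psi'\|=O(|az_1|)$ on $\lambda^nC$. Together with (1), this shows that the frame
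$$\big(\psi'/(az_1),\ z_1Z\big)$$
is bounded there. Its determinant is $-1$. With respect to this frame and its $*$-conjugate, $A$ is diagonal, with entries of moduli $|z_1/z_1^*|^{\pm1}$. These are bounded by Lemma 3.1, which proves the claim.

By the maximum principle and Liouville's theorem, $A$ is constant. Integrating, we find an affine antiholomorphic map $\sigma$ with $\sigma(\psi(x))=\psi(\bar x)$. It fixes $H$ pointwise, and hence also $J^*$.

Since $J^*$ is invariant and Zariski dense, $\sigma$ is an involution commuting with the original automorphism $f$. An affine change of coordinates turns $\sigma$ into complex conjugation. Then $f$ is real and $J^*\subset\mathbb R^2$. ∎

## 4. Formal linearizations

This section applies to any saddle point of any $f$.

### 4.1. Homoclinic curves

We call $\Psi$ a *linearization* if $\widehat L=L$ and the Jacobian of $\Psi$ is $1$. If $\widehat L=L$, the second condition can always be achieved. Indeed, the Jacobian $J$ is then $L$-invariant, and one composes $\Psi$ with the inverse of $(x,y)\mapsto(x,\int_0^yJ\,dy)$.

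If $\lambda^i\mu^j=1$ with $i,j\ge 1$, we may compose a linearization with the formal time-one map of the Hamiltonian $\kappa x^{i+1}y^{j+1}$:
$$(x,y)\mapsto\big(x+\kappa(j+1)x^{i+1}y^j+\cdots,\ y-\kappa(i+1)x^iy^{j+1}+\cdots\big). \tag{4}$$
The result is again a linearization. An infinite sequence of such changes with increasing $(i,j)$ converges formally, and alters each finite jet along the axes only finitely many times.

Fix a linearization. For $h\in H$, consider the formal curves
$$\begin{aligned}U_h(t)&=T_h(x_h+t/c_h,\,0)=\big(t+P_h(t),\ y_h+u_ht+A_h(t)\big),\\ S_h(\tau)&=T_h^{-1}(0,\,y_h+\tau/c_h)=\big(x_h+s_h\tau+B_h(\tau),\ \tau+Q_h(\tau)\big),\end{aligned}$$
where $P_h,A_h,B_h,Q_h$ have order at least two. These are the unstable and stable manifolds at $h$, each with an affine parameter, written in the chart attached to the other one.

### 4.2. A convergence criterion

**Proposition 4.1.** *Suppose that, for some $h\in H$, the first component of $T_h$ depends only on $x-s_hy$. Then $\Psi$ is entire.*

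**Proof.** Put $s=s_h$ and write $\Psi(x+sy,y)=\sum w_j(x)y^j$. The $w_j$ are entire. Since $T_h$ has Jacobian $1$, the hypothesis gives
$$\sum w_j(x_h+X)y^j=\Psi\big(\xi(X),\ \eta(X)+y/\xi'(X)\big),\tag{5}$$
where $(\xi,\eta)(X)=T_h(x_h+X,0)$.

**(1)** We first show that
$$M_k=\max_{1\le j\le k}\ \sup_{|x|\le1}\|w_j(x)\|^{1/j}$$
is bounded. Suppose not. Let $k\to\infty$ through indices for which the maximum is attained at $j=k$, and write $M=M_k$. All constants below are independent of $k$.

Modulo $y^{k+1}$, the series $\Psi$ agrees with a holomorphic map bounded by a constant on $\{|x|\le\frac12,\ |y|\le\frac1{2M}\}$. For fixed $n\in\mathbb Z$, the identity $\Psi=f^n\Psi L^{-n}$ then yields, for large $k$,
$$\|w_k(x)\|\le C_n\,(2M|\mu|^{-n})^k\qquad\text{for }|x|\le|\lambda|^n/4 .$$

The subharmonic functions $\frac1k\log\|w_k\|-\log M$ are thus locally bounded above, and their maximum on the unit disc is $0$. A subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $v\not\equiv-\infty$ with $v\le\alpha\log|x|+C$ everywhere. A subharmonic function on $\mathbb C^*$ that is bounded above is constant. Hence
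$$v=\alpha\log|x|+\text{const}.\tag{6}$$

**(2)** We now estimate $w_k$ near $x_h$ by means of (5). Fix $\epsilon_0>0$ such that, for large $k$, one has $|\lambda^i\mu^j|\le|\mu|/2$ whenever $i\le\epsilon_0k$ and $i+j>k$. Put $\rho=c/M$, where $c>0$ is small, and
$$\Sigma_l=\sum_{i\le\epsilon_0k,\ 1\le i+j\le l}\|\pi_{ij}\|\rho^{i+j}.$$

By step (1), $\Sigma_k\le Cc$. The equation $f\Psi=\Psi L$ expresses $(\lambda^i\mu^j-Df(p))\pi_{ij}$ through the non-linear part of $f$. For $i\le\epsilon_0k$ and $i+j>k$, these matrices have bounded inverses. So, for $l\ge k$, we have $\Sigma_{l+1}\le Cc+C\Sigma_l^2$ as long as $\Sigma_l\le1$. For small $c$, it follows that
$$\widetilde\Psi=\sum_{i\le\epsilon_0k}\pi_{ij}x^iy^j$$
is holomorphic and bounded by a constant on the bidisc of radius $\rho$.

Choose $n=O(\log M)$ with $|\mu|^n(|y_h|+2)\le\rho/2$. The map $f^{-n}\widetilde\Psi L^n$ agrees with $\Psi$ up to order $\lfloor\epsilon_0k\rfloor$ in $x$. It stays within distance $1$ of $\chi(y)$ for $|x|\le M^{-C_1}$ and $|y|\le|y_h|+2$. Its Jacobian equals $1$ on the $y$-axis.

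Use this map in place of $\Psi$ to define $\xi,\eta$ and the right-hand side of (5). By the Cauchy estimates and the inverse function theorem, the result is holomorphic and bounded for $|X|\le M^{-C_2}$ and $|y|\le|c_h|/2$. It agrees with (5) modulo $X^{\lfloor\epsilon_0k\rfloor}$.

Thus there is $\epsilon_1>0$ such that, for $i\le\epsilon_1k$, the coefficient of $X^i$ in $w_k(x_h+X)$ has norm at most $C^kM^{k/2}$. Bounding the other coefficients by step (1), we get
$$\|w_k(x_h+X)\|\le C^kM^{k/2}+(CM)^k|X|^{\epsilon_1k}\qquad\text{for }|X|\le\tfrac12 .$$
Since $M\to\infty$, this gives $v(x_h+X)\le\epsilon_1\log|X|+C$. That contradicts (6), because $x_h\neq0$.

Hence $M_k$ is bounded. The series $\Psi$ converges near the origin and, by equivariance, near both axes. In particular, $T_h$ converges.

**(3)** Let $\{|y|<r(x)\}$ and $\{|y|<r_s(x)\}$ be the domains of convergence of the Hartogs series $\sum\pi_jy^j$ and $\sum w_jy^j$. Each of $-\log r$ and $-\log r_s$ is subharmonic or identically $-\infty$. Moreover, $r(\lambda x)=|\mu|r(x)$. If $\Psi$ is not entire, the argument used for (6) gives
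$$r(x)=\rho_0|x|^{-\alpha},\qquad 0<\rho_0<\infty.$$

It follows that $r_s(x)\ge(\rho_0+o(1))|x|^{-\alpha}$ at infinity. By (5), $r_s(x)\ge\text{const}\cdot|x-x_h|^{-\alpha}$ near $x_h$. The function $-\log r_s-\alpha\log|x-x_h|$ is therefore bounded above on $\mathbb C\setminus\{x_h\}$, and hence constant (possibly $-\infty$). So $r_s(x)\ge\rho_0|x-x_h|^{-\alpha}$ everywhere.

Undoing the shear, we find
$$r(x)\ge\rho_0|x-x_h|^{-\alpha}\big(1-O(|x|^{-1-\alpha})\big)\qquad\text{as }x\to\infty .$$
For $x=Rx_h$ with $R$ large, the right-hand side is $r(x)(1+\alpha/R+o(1/R))$. This is a contradiction. ∎

### 4.3. Non-vanishing of the slopes

**Proposition 4.2.** *For any linearization, neither $h\mapsto s_h$ nor $h\mapsto u_h$ vanishes identically.*

**Proof.** By the symmetry between $f$ and $f^{-1}$, it suffices to exclude $s\equiv0$. Assume that $s\equiv0$.

**(1)** We make all curves $S_l$ vertical. Write them as graphs $x=x_l+\beta_ly^r+\cdots$, where $r\ge2$ is minimal such that $\beta\not\equiv0$.

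Fix $k\in H$. Let $\sigma(\xi)$ be the slope $dx/dy$ at $y=0$ of the formal curve $T_k^{-1}\{x=\xi\}$. The stable curve at $[k,l]^n$ is $T_k^{-1}L^{-n}S_l$, and $L^{-n}S_l$ is the graph $x=\varepsilon x_l+\varepsilon\varepsilon'^r\beta_ly^r+\cdots$. The vanishing of its slope reads
$$\sigma\big(\varepsilon x_l(1+o(1))\big)+r\,\varepsilon\varepsilon'^r\beta_l\,y_k^{r-1}c_k^{-2}=o(\varepsilon\varepsilon'^r).$$

If $i$ is the order of $\sigma$, comparing leading terms gives $\lambda^{i-1}\mu^r=1$ and $\beta_l=\kappa x_l^i$, with $\kappa$ independent of $l$. A change (4) removes $\beta$. Repeating this, we make every $S_l$ vertical.

Now the curves $T_k^{-1}\{x=\varepsilon x_l\}$ are vertical to all orders in $\varepsilon$. Hence the first component of each $T_k$ depends only on $x$. By Proposition 4.1, $\Psi$ is entire. By (5), $\Psi(x_k,y)=\chi(y_k+y/c_k)$ for all $k$ and $y$.

**(2)** The continuous plurisubharmonic function $G^+\Psi$ thus vanishes on $E\times\mathbb C$. Given a disc $D$ centred at $0$, take $C>\sup_Dg$. Over $D$, the Hartogs radius of the pseudoconvex set $\{G^+\Psi<C\}$ is infinite on the non-polar set $E\cap D$. It is therefore infinite on all of $D$. So $G^+\Psi(x,\cdot)$ is bounded, and hence constant. In particular, $\theta(N)=0$ where $g>0$; that is, $N$ is proportional to $Z$ there.

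We have $N(\lambda^nx)=\mu^{-n}Df^nN(x)$. For $|x|\le1$, the orbit of $\psi(x)$ stays in a fixed compact set until it enters $V$. From then on, (1) applies. Hence $\|N(\lambda^nx)\|\le C^{n+1}$, and $N$ is a polynomial.

If $g(x)>0$, then (1) also shows that $N(\lambda^nx)\to0$. Thus $N=0$, contrary to $\omega(\psi',N)=1$. ∎

**Corollary 4.3.** *There is no linearization for which all transition maps are affine.*

**Proof.** Suppose there is one, and choose $h$ with $s_h\ne0$. By Proposition 4.1, $\Psi$ is entire. It maps both the $y$-axis and the line $x=x_h+s_hy$ onto the injectively immersed curve $W^s(p)$. At the point where these lines cross, $D\Psi$ has rank one. This is impossible, since the Jacobian is $1$. ∎

## 5. Proof of Theorem 2.2

### 5.1. The reality condition

Choose a saddle point $p\in O$. By Lemma 2.1(3), $\lambda/|\lambda|$ is a root of unity. Passing to an iterate, we assume that $\lambda>1$, and that either $\mu>0$ or $\mu/|\mu|$ has infinite order.

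By Lemma 2.1(2), the closure of $\{c_h/|c_h|\}$ is a closed subsemigroup of the circle, and hence a subgroup. By Lemma 2.1(3), it is a proper subgroup, and so it is finite. Consequently,
$$\Theta_n=\frac{c_{[h,k]_n}}{c_hc_k}\quad\text{is real for all }h,k\in H\text{ and all large }n. \tag{7}$$

By Theorem 2.3, it suffices to show that $f$ or $f^{-1}$ is unstably real. Suppose that neither is. Then the following holds.

**(N)** *Neither the $x_h$ nor the $y_h$ lie in a finite union of real lines through $0$.*

In particular, no non-zero homogeneous polynomial in $x,\bar x$ vanishes at all $x_h$, and the same is true for the $y_h$. We will contradict Corollary 4.3.

**Lemma 5.1.** *A linearization exists.*

**Proof.** Otherwise there are resonances, so $\mu>0$, and
$$\widehat L=\big(\lambda x(1+ax^iy^j+\cdots),\ \mu y(1+bx^iy^j+\cdots)\big),\qquad(a,b)\ne(0,0).$$
Since $f$ has constant Jacobian, $(i+1)a+(j+1)b=0$. Thus $a\ne0$.

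The first component of $\widehat L^n$ is $\lambda^nx(1+nax^iy^j+\cdots)$. Expand $\Theta_n$ in the scale $n^r\varepsilon^w$. The first term with $r>0$ is $n\varepsilon^i(i+1)a\,x_k^iy_h^j$. By (7), it is real for all $h,k$, which contradicts (N). ∎

Fix a linearization. The point $[h,k]_n$ is given by $L^nU_h(t)=S_k(\tau)$, that is,
$$t+P_h(t)=\varepsilon\big(x_k+s_k\tau+B_k(\tau)\big),\qquad \tau+Q_k(\tau)=\varepsilon'\big(y_h+u_ht+A_h(t)\big).$$
Taking the determinant of the two tangent vectors, we get
$$\Theta_n=(1+P_h'(t))(1+Q_k'(\tau))-\varepsilon\varepsilon'\,(u_h+A_h'(t))(s_k+B_k'(\tau)). \tag{8}$$

Write
$$P'=\sum_{i\ge1} p_it^i,\qquad A'=\sum_{i\ge1} a_it^i,\qquad Q'=\sum_{j\ge1} q_j\tau^j,\qquad B'=\sum_{j\ge1} b_j\tau^j.$$
In the formulas below, $y,u,p_i,a_i$ are evaluated at $h$, while $x,s,q_j,b_j$ are evaluated at $k$. A coefficient whose index is not a positive integer is understood to be zero.

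Suppose that $\mu/|\mu|$ has infinite order. Then (7) forces the coefficient of $\varepsilon^i\varepsilon'^j$ in (8) to be real for $j=0$ and to vanish for $j>0$. The terms in $\varepsilon$ and $\varepsilon'$, with (N), give $p_1\equiv q_1\equiv0$. The term in $\varepsilon\varepsilon'$ then gives $u_hs_k=0$ for all $h,k$, contrary to Proposition 4.2.

Hence $\mu>0$ and $\varepsilon'=\varepsilon^\alpha$. Our remaining hypotheses are symmetric in $f$ and $f^{-1}$, so we may assume that $\alpha\ge1$. By (7), *the coefficient of every power $\varepsilon^w$ in (8) is real.*

### 5.2. Differentiation along homoclinic points

The $x$-coordinate of $[k,l]^n$ is $x_k+\varepsilon x_l/c_k+o(\varepsilon)$. We say that a function $F$ on $H$ is *$x$-differentiable*, with derivative $\dot F$, if
$$F([k,l]^n)=F(k)+\dot F(k)\,\varepsilon x_l/c_k+o(\varepsilon)\qquad\text{for all }k,l\in H.$$
Similarly, $y$-differentiability is defined by the points $[l,h]_n$ and the increments $\varepsilon'y_l/c_h$.

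By (N), the increments span $\mathbb C$ over $\mathbb R$. So *a real-valued differentiable function has derivative zero*.

**Lemma 5.2.** *The slope $s$ is $x$-differentiable with $\dot s=-q_1$, and $u$ is $y$-differentiable with $\dot u=-p_1$. If $q_j\equiv0$ for $j\alpha\le1$, then all coefficients of $S_k$ are $x$-differentiable. If $p_i\equiv0$ for $i\le\alpha$, then all coefficients of $U_h$ are $y$-differentiable.*

**Proof.** The stable curve at $[k,l]^n$ is $T_k^{-1}L^{-n}S_l$. As an unparameterized curve, $L^{-n}S_l$ is the line $\{x=\varepsilon x_l\}$ up to $o(\varepsilon)$. Under the stated condition on the $q_j$, this holds also for the parameterized curves. The coefficients of $T_k^{-1}\{x=\xi\}$ are power series in $\xi$, which gives differentiability.

Write $T_k=(\xi,\eta)$. The level curves of $\xi$ have slope $-\xi_y/\xi_x$, so
$$\dot s=-\partial_x(\xi_y/\xi_x)=-(\partial_y+s\,\partial_x)\log\xi_x .$$
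Since the Jacobian is $1$, along $S_k$ we have $\xi_x=dy/d\eta=c_k(1+Q_k')$. Hence $\dot s=-q_1$. The statements about $U_h$ are symmetric. ∎

### 5.3. Straightening the homoclinic curves

Give $p_i$, $q_j$, $a_i$, $b_j$ the *weights* $i$, $j\alpha$, $1+\alpha+i$, $1+\alpha+j\alpha$, respectively. These are the orders in $\varepsilon$ at which they enter (8).

If $i=j\alpha$, a change (4) adds $-\kappa y^j$ to $p_i$ and $\kappa x^i$ to $q_j$, for any prescribed $\kappa$. The other coefficients of weight at most $i$ are unchanged.

**Lemma 5.3.** *The linearization can be chosen so that all coefficients of weight at most $\alpha$ vanish identically.*

**Proof.** For $i<\alpha$, we find successively that $p_ix^i$ is real, so $p_i\equiv0$ by (N). At order $\alpha$, the sum $p_\alpha x^\alpha+q_1y$ is real. If $\alpha$ is not an integer, this gives $q_1\equiv0$.

Let $\alpha$ be an integer. Using two points $h$ with $\mathbb R$-independent $y_h$, we see that $q_1$ is an $\mathbb R$-linear function of $x^\alpha$. After a change (4), we therefore have
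$$q_1=\gamma\,\bar x^{\alpha},\qquad p_\alpha=\bar\gamma\,\bar y$$
for a constant $\gamma$. If $\alpha>1$, then $q_1$ is $x$-differentiable by Lemma 5.2, and so $\gamma=0$.

Let $\alpha=1$. Put $\tilde u=u-\bar\gamma|y|^2$ and $\tilde s=s-\gamma|x|^2$. The coefficient of $\varepsilon^2$ in (8) equals
$$(p_2-\tfrac12p_1^2)\,x^2+(q_2-\tfrac12q_1^2)\,y^2-\tilde u\tilde s+2|\gamma xy|^2 .$$

If $\tilde u$ is an $\mathbb R$-linear function of $y^2$, then $u=\bar\gamma|y|^2+\kappa y^2+\kappa'\bar y^2$. The $y$-differentiability of $u$ gives $\bar\gamma y+2\kappa'\bar y\equiv0$, and so $\gamma=0$.

Otherwise, take a real linear combination over finitely many $h$ that annihilates $y^2$ but not $\tilde u$. We obtain constants $\kappa$ and $\nu\ne0$ such that
$$\operatorname{Im}(\kappa x^2-\nu s)+\operatorname{Im}(\nu\gamma)|x|^2\equiv0 .$$
Differentiating, with $\dot s=-\gamma\bar x$, we get
$$2\kappa x+\big(\nu\gamma+2\sqrt{-1}\operatorname{Im}(\nu\gamma)\big)\bar x\equiv0 .$$
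By (N), the coefficient of $\bar x$ vanishes. Hence $\gamma=0$ in this case too. ∎

From now on, all coefficients of $U_h$ and $S_k$ are differentiable, and $\dot u=\dot s=0$.

**Lemma 5.4.** *The linearization can be chosen so that $P_h=A_h=B_h=Q_h=0$ for all $h\in H$.*

**Proof.** Let $w>\alpha$, and assume that all coefficients of weight less than $w$ vanish identically. Put $i=w-1-\alpha$ and $j=i/\alpha$. The coefficient of $\varepsilon^w$ in (8) is
$$F=p_wx^w+q_{w/\alpha}\,y^{w/\alpha}-a_i\,s\,x^i-u\,b_j\,y^j,\tag{9}$$
with the additional term $-us$ if $w=1+\alpha$. It is real for all $h,k$.

**(1)** Let $w>1+\alpha$. We show that $b_j\equiv0$. Fix $k$, and evaluate $F$ at $[l,h]_n$ in place of $h$.

By the induction hypothesis, $L^nU_l$ is, up to $o(\varepsilon\varepsilon')$, an affinely parameterized line of slope $v=\varepsilon\varepsilon'u_l$. It meets $S_h$ at a parameter $\tau\sim\varepsilon'y_l$. Put
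$$W(\tau,t)=T_h\big(S_h(\tau)+(t/c_h,\,0)\big).$$
The direction $(1,v)$ is proportional to $(1,0)+v(1+o(1))S_h'(0)$. Hence
$$U_{[l,h]_n}(t)=W(\tau,t)+\frac{vt}{c_h}\,\partial_\tau W(0,t)+o(\varepsilon\varepsilon'). \tag{10}$$
No further normalization of $t$ is needed, since the first component of $\partial_tW(\tau,0)$ is $1+Q_h'(\tau)=1+o(\varepsilon\varepsilon')$ and $\partial_\tau W(0,0)$ is vertical.

The second term of (10) adds $v/c_h^2$ to $u$. It adds nothing to $p_w$ or $a_i$. Indeed, its contribution to a coefficient is proportional to the derivative of the preceding one. That preceding coefficient is either identically zero or equal to $u$, and $\dot u=0$. Therefore
$$F([l,h]_n)=F(h)+\sum_{r\ge1}F_r\tau^r-\varepsilon\varepsilon'\,u_l\,b_j(k)\,y_h^jc_h^{-2}+o(\varepsilon\varepsilon'),$$
where the $F_r$ do not depend on $l$.

Since $F$ is real, (N) gives successively $F_r=0$ for $r\alpha<1+\alpha$. If $r\alpha=1+\alpha$, then $F_ry_l^r-u_lb_j(k)y_h^jc_h^{-2}$ is real for all $l$. Differentiating in $l$ gives $F_r=0$ again.

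Thus $u_l\,b_j(k)\,y_h^jc_h^{-2}$ is real for all $l,h$. Some $u_l$ is non-zero by Proposition 4.2, and the $c_h$ have finitely many arguments. So $b_j(k)=0$ by (N).

This argument did not use $\alpha\ge1$. Exchanging the stable and unstable directions gives $a_i\equiv0$.

**(2)** For any $w>\alpha$, we now know that $p_wx^w+q_{w/\alpha}y^{w/\alpha}$ is real, up to the term $-us$, whose derivatives vanish.

Differentiating in $k$ gives $p_w=-\kappa y^{w/\alpha}$ for a constant $\kappa$. Differentiating then in $h$ gives $q_{w/\alpha}=\kappa x^w$. Here $\kappa=0$ unless both $w$ and $w/\alpha$ are integers. In that case, a change (4) removes both coefficients.

The weights form a discrete set, so the lemma follows by induction. ∎

### 5.4. Conclusion

Take the linearization of Lemma 5.4, and fix $k\in H$. The curve $L^nU_h$ is a line of slope $v=\varepsilon\varepsilon'u_h$ through $S_k(\tau)$, where $\tau\sim\varepsilon'y_h$. Its image under $T_k$ is $U_{[h,k]_n}$, again an affinely parameterized line. So, for each $r\ge2$, the formal series
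$$R(\tau,v)=\partial_t^r\,T_k\big(S_k(\tau)+t(1,v)\big)\big|_{t=0}$$
vanishes to all orders in $\varepsilon$ under this substitution.

Suppose that $R\ne0$. Give $\tau$ and $v$ the weights $\alpha$ and $1+\alpha$, and let $R_0$ be the part of $R$ of lowest weight. Then $R_0(y_h,u_h)=0$ for all $h$. Since $\dot u=0$, repeated differentiation shows that all derivatives of $R_0$ in the first variable also vanish at these points.

Choosing $h$ with $u_h\neq0$, we get $R_0(\cdot,u_h)\equiv0$. By weighted homogeneity, $R_0=0$, a contradiction.

Hence $R=0$ for every $r\ge2$, and $T_k$ is affine. This holds for all $k$ and contradicts Corollary 4.3. Thus $f$ or $f^{-1}$ is unstably real, and Theorem 2.2 follows from Theorem 2.3. ∎

## References

[BK] E. Bedford, K. Kim, No smooth Julia sets for polynomial diffeomorphisms of ℂ² with positive entropy, arXiv:1506.01456.

[BLS] E. Bedford, M. Lyubich, J. Smillie, Polynomial diffeomorphisms of ℂ². IV: The measure of maximal entropy and laminar currents, *Invent. Math.* 112 (1993).

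[BS1] E. Bedford, J. Smillie, Polynomial diffeomorphisms of ℂ²: currents, equilibrium measure and hyperbolicity, *Invent. Math.* 103 (1991).

[BS2] E. Bedford, J. Smillie, Real polynomial diffeomorphisms with maximal entropy: tangencies, *Ann. of Math.* 160 (2004).

[CD1] S. Cantat, R. Dujardin, Some rigidity results for polynomial automorphisms of ℂ², arXiv:2411.10339.

[CD2] S. Cantat, R. Dujardin, Multiplier rigidity for complex Hénon maps, arXiv:2603.09445.

[DL] R. Dujardin, M. Lyubich, Stability and bifurcations for dissipative polynomial automorphisms of ℂ², *Invent. Math.* 200 (2015).

[ES] A. Eremenko, S. van Strien, Rational maps with real multipliers, *Trans. Amer. Math. Soc.* 363 (2011).

[F] P. Fatou, Sur les équations fonctionnelles (troisième mémoire), *Bull. Soc. Math. France* 48 (1920).

[FM] S. Friedland, J. Milnor, Dynamical properties of plane polynomial automorphisms, *Ergodic Theory Dynam. Systems* 9 (1989).

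[HO] J. Hubbard, R. Oberste-Vorth, Hénon mappings in the complex domain I, *Publ. Math. IHÉS* 79 (1994).

[JX] Z. Ji, J. Xie, Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics, *Forum Math. Pi* 11 (2023).

[PM] R. Pérez-Marco, Total convergence or general divergence in small divisors, *Comm. Math. Phys.* 223 (2001).
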